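\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand*\axiomfont[1]{\textsf{\textup{#1}}}
\newcommand{\gch}{\axiomfont{GCH}}
\newcommand{\sch}{\axiomfont{SCH}}
\newcommand{\ap}{\axiomfont{AP}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\def\br{\blacktriangleright}
\def\s{\subseteq}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\add}{Add}
\DeclareMathOperator{\col}{Col}

\title[The tree property and approachability]{The tree property and approachability\\ at successors of singular cardinals}
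\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give conditions under which a graded notion of forcing, of the kind that underlies $\Sigma$-Prikry forcing, forces the tree property at the successor of a singular cardinal. The large cardinals involved need only be generic, and the posets that resurrect them may collapse the successor. We deduce that the tree property at the successor of a singular strong limit cardinal is consistent with approachability, whether or not the Singular Cardinal Hypothesis holds there. We also solve a problem left open by the work of Fontanella and Magidor, as follows.

{\bf Theorem.} If $\gch$ holds and there are infinitely many supercompact cardinals, then in some forcing extension $\gch$ and $\ap_{\aleph_\omega}$ hold, $\aleph_{\omega+1}$ has the tree property, and any finitely many stationary subsets of $\aleph_{\omega+1}$ reflect simultaneously.
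\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By K\"onig's lemma, an infinite tree with finite levels has an infinite branch. A regular cardinal $\mu$ has the \emph{tree property} iff every tree of height $\mu$ with levels of size less than $\mu$ has a cofinal branch. Aronszajn showed that $\aleph_1$ does not have this property. Much work has gone into finding out which other small cardinals can have it, and in the company of which other principles.

Two such principles are \emph{stationary reflection} and Shelah's \emph{approachability property} $\ap_\nu$. Jensen's $\square_\nu$ decides all three: it implies $\ap_\nu$, and it refutes both reflection and the tree property at $\nu^+$. Cummings, Friedman, Magidor, Rinot and Sinapova \cite{eightfold} proved that, at double successors, all eight Boolean combinations of the three are consistent.

At successors of singular cardinals the picture is less complete. Magidor \cite{Mag82} obtained stationary reflection at $\aleph_{\omega+1}$ by collapsing an $\omega$-sequence of supercompact cardinals. Magidor and Shelah \cite{MS96} obtained the tree property at $\aleph_{\omega+1}$ by a more delicate construction. Their hypothesis was reduced by Sinapova \cite{Sin12}, and a simpler construction was found by Neeman \cite{Nee14}; for stronger tree properties, see \cite{HS20,Adk26}. Neeman \cite{Nee09} also showed that the tree property at $\kappa^+$ is consistent with the failure of the Singular Cardinal Hypothesis ($\sch$) at $\kappa$. Fontanella and Magidor \cite{FM17} combined the tree property with reflection at $\aleph_{\omega^2+1}$, and the case of $\aleph_{\omega+1}$ remained open.

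There is a reason for the difficulty. By a theorem of Shelah (see \cite{She79,Eis10}), if $\aleph_\omega$ is a strong limit and every stationary subset of $\aleph_{\omega+1}$ reflects, then $\ap_{\aleph_\omega}$ holds. And, to the best of our knowledge, it was not known whether approachability is compatible with the tree property at the successor of \emph{any} singular cardinal.

To see the obstacle, let $\nu$ be singular of countable cofinality and let $T$ be a $\nu^+$-tree. The usual argument has two steps. First, an elementary embedding with a small critical point yields an unbounded set of levels on which a narrow part of $T$ is highly connected. Then, an embedding with a large critical point finds a branch in that part. The second step tolerates generic embeddings. The first has relied on an embedding that exists in the ground model, and such embeddings produce non-approachable points \cite{She79}. If the first embedding is merely generic, then the set of levels is found in an extension in which $\nu^+$ has been collapsed, and it has to be brought back.

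Poveda, Rinot and Sinapova face a similar task in their analysis of stationary reflection in $\Sigma$-Prikry extensions \cite[\S5]{PRS}. Their posets are graded by $\omega$. They replace a name by its traces on the individual grades, and apply compactness to each grade in an auxiliary extension which need not preserve the successor cardinal. To put the grades back together, they bound the relevant ordinals over a small tree of conditions and then pass to a lower bound of a decreasing $\omega$-sequence.

Our argument for trees has a similar shape. The outcome is Theorem~\ref{transfer}, a sufficient condition for a graded poset to force the tree property, in which \emph{all} the embeddings may be generic. Already for the trivial poset, it shows that Magidor's model of 1982 has the tree property.

\begin{theorem}\label{thmA}
Suppose that $\gch$ holds and there are infinitely many supercompact cardinals. Then there is a forcing extension in which:
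\begin{itemize}
\item $\gch$ and $\ap_{\aleph_\omega}$ hold;
\item $\aleph_{\omega+1}$ has the tree property;
\item any finitely many stationary subsets of $\aleph_{\omega+1}$ reflect simultaneously.
\end{itemize}
\end{theorem}

Applying it instead to the $\Sigma$-Prikry poset of Gitik and Sharon \cite{GS08}, we find that the failure of approachability is not an essential feature of Neeman's model.

\begin{theorem}\label{thmB}
Suppose that $\kappa$ is the first term of a strictly increasing $\omega$-sequence of Laver-indestructible supercompact cardinals. Then there is a forcing extension in which:
\begin{itemize}
\item $\kappa$ is a strong limit of countable cofinality and $2^\kappa>\kappa^+$;
\item $\ap_\kappa$ holds and $\kappa^+$ has the tree property;
\item some stationary subset of $\kappa^+$ does not reflect.
\end{itemize}
\end{theorem}

\begin{remark}
The main new ingredient is Lemma~\ref{diagonal}, together with its use in Lemmas \ref{generic-levels} and~\ref{stem-branch}. A tree of conditions of height $\omega$ also occurs in the proof by Magidor and Shelah \cite{MS96} that $\sigma$-closed forcing adds no branches to $\nu^+$-trees. Lemma~\ref{branches} is a version of the branch preservation lemmas of \cite{Sin12,Nee14}, and we use Neeman's argument by mutual genericity. Lemmas \ref{large-sets} and~\ref{real-branch} adapt the last steps of \cite{Nee09}. The facts collected in Section~\ref{magidor} are known from the work of Magidor and Shelah \cite{Mag82,She79}, and are proved here for completeness.
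\end{remark}

\subsection{Notation and conventions}
Stronger conditions are smaller. A poset is \emph{$\theta$-closed} iff all decreasing sequences of length less than $\theta$ have lower bounds, and \emph{$\sigma$-closed} means $\aleph_1$-closed. A \emph{generic embedding} is an elementary embedding $j:V\rightarrow M$, defined in a forcing extension of $V$, with $M$ transitive. The pointwise image of $x$ is $j[x]$. We let $E^\mu_\theta$ be the set of ordinals below $\mu$ of cofinality $\theta$, and similarly for $E^\mu_{<\theta}$.

Let $\vec a=\langle a_\xi\mid\xi<\nu^+\rangle$ be a sequence of bounded subsets of $\nu^+$. A limit ordinal $\delta<\nu^+$ is \emph{approachable} with respect to $\vec a$ iff there is a cofinal $e\s\delta$ of order type $\cf(\delta)$ such that $e\cap\beta\in\{a_\xi\mid\xi<\delta\}$ for all $\beta<\delta$. The principle $\ap_\nu$ asserts that, for some $\vec a$, club many $\delta$ are approachable. Stationary sets \emph{reflect simultaneously} iff there is an ordinal $\delta$ of uncountable cofinality in which all of them are stationary.

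From now on, $\langle\nu_n\mid n<\omega\rangle$ is a strictly increasing sequence of regular uncountable cardinals, $\nu$ is its supremum, and $\mu:=\nu^+$.

\section{An abstract setup}\label{setup}

\begin{definition}\label{stems}
Let $\mathbb P=(P,\le)$ be a poset with a greatest element $\one$, and let $\ell:P\rightarrow\omega$ and $c:P\rightarrow\nu$. Call $\ell(p)$ the \emph{length} of $p$ and $c(p)$ the \emph{stem} of $p$. We say that $(\mathbb P,\ell,c)$ is a \emph{poset with stems} iff all of the following hold:
\begin{enumerate}
\item\label{s1} if $q\le p$, then $\ell(q)\geq\ell(p)$;
\item\label{s2} the sets $H_n:=\{c(p)\mid \ell(p)=n\}$, for $n<\omega$, are pairwise disjoint, and each is bounded in $\nu$;
\item\label{s3} compatible conditions of the same length have the same stem;
\item\label{s4} any countably many conditions with the same stem have a common extension with that stem.
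\end{enumerate}
\end{definition}

Some comments are in order.
\begin{itemize}
\item The maps $\ell$ and $c$ play the roles that they play in a $\Sigma$-Prikry triple \cite[\S2]{PRS}. The additional demand is that $c$ take few values on each grade.
\item We write $\ell(h):=n$ for $h\in H_n$. We call $q\le p$ an \emph{$n$-step extension} of $p$ iff $\ell(q)=\ell(p)+n$.
\item In examples, stems need not be ordinals. As long as $|H_n|<\nu$ for all $n$, they can be recoded as such.
\item By Clause~\eqref{s4}, $\mathbb P$ has the $\mu$-chain condition.
\item The definition is inherited by the cone below any condition.
\end{itemize}

We shall use two kinds of auxiliary posets, one for each of the two steps described in the introduction.

\begin{definition}\label{narrows}
A poset $\mathbb Q$ \emph{narrows} $\mathbb P$ iff $\mathbb Q$ is $\sigma$-closed and forces that there is a generic embedding $j:V\rightarrow M$ such that:
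\begin{enumerate}
\item $j[\mu]\in M$ and $\sup(j[\mu])<j(\mu)$;
\item\label{n2} in $M$, the poset $j(\mathbb P)$ adds no new functions from $\mu$ to $\omega$.
\end{enumerate}
\end{definition}

Clause~\eqref{n2} is the only place where a Prikry property of $\mathbb P$ will be needed.

\begin{definition}\label{suitable}
Let $\rho<\nu$ be an infinite cardinal. A poset $\mathbb R$ is \emph{$\rho$-suitable} iff all of the following hold, with $\rho^+$ computed in $V$:
\begin{enumerate}
\item\label{r1} $\mathbb R$ forces that there is a generic embedding $i:V\rightarrow N$ with $\crit(i)>\rho$ and $\sup(i[\mu])<i(\mu)$;
\item\label{r2} $\mathbb R$ forces that each subset of $V$ of size at most $\rho$ is contained in a set from $V$ that has size at most $\rho$ in $V$;
\item\label{r3} for every $r\in\mathbb R$, there is a forcing extension of $V$ in which $\rho^+$ is a cardinal, $\cf(\mu)>\rho^+$, and there is a sequence $\langle G_\xi\mid\xi<\rho^+\rangle$ of $\mathbb R$-generic filters over $V$, all containing $r$, any two of which are mutually generic.
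\end{enumerate}
\end{definition}

Neither $\mathbb Q$ nor $\mathbb R$ is required to preserve $\mu$.

\section{Examples}\label{examples}

\subsection{The trivial poset}\label{trivial}
Let $\mathbb P$ be $\omega$ with the reverse ordering, and let $\ell$ and $c$ be the identity. This is a poset with stems, and forcing with it adds nothing. In particular, Definition~\ref{narrows}\eqref{n2} holds automatically.

\subsection{Diagonal supercompact Prikry forcing}\label{GS}
Suppose that $\kappa:=\nu_0$ is inaccessible and that, for each $n<\omega$, $\nu_n^{<\kappa}=\nu_n$ and $U_n$ is a normal fine $\kappa$-complete ultrafilter on $\mathcal P_\kappa(\nu_n)$. Write $x\prec y$ iff $x\s y$ and $\otp(x)<\otp(y\cap\kappa)$. A condition has the form
$$p=\langle x_0,\dots,x_{n-1},A_n,A_{n+1},\dots\rangle,$$
where $x_k\in\mathcal P_\kappa(\nu_k)$, $x_0\prec\dots\prec x_{n-1}$, and $A_k\in U_k$. It is extended by choosing finitely many further $x_k$'s from the corresponding $A_k$'s and shrinking the remaining $A_k$'s. Set $\ell(p):=n$ and $c(p):=\langle x_0,\dots,x_{n-1}\rangle$.

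As $|H_n|\leq\nu_n$ and the ultrafilters are countably complete, this is a poset with stems. It is among the examples of $\Sigma$-Prikry posets in \cite[\S3]{PRS}.

\begin{fact}[\cite{GS08}; see also \cite{Nee09}]\label{GSfact}
This poset adds no bounded subsets of $\kappa$. It forces that $|\nu|=\kappa$, that $\mu=\kappa^+$, and that every regular cardinal of the ground model in the interval $[\kappa,\nu)$ has countable cofinality.
\end{fact}

\subsection{Closed posets}

\begin{prop}\label{closed}
If $\rho<\nu$ and $\mathbb R$ is $\rho^{++}$-closed, then $\mathbb R$ satisfies Clauses \eqref{r2} and \eqref{r3} of Definition~\ref{suitable}.
\end{prop}
\begin{proof}
Clause~\eqref{r2} is clear. For Clause~\eqref{r3}, force with the full-support product of $\rho^+$ copies of the cone below $r$. This product is again $\rho^{++}$-closed.
\end{proof}

\subsection{Closed posets times Cohen forcing}

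\begin{prop}\label{cohen}
Suppose that $V=V_0[B]$, where $B$ is generic for a poset $\add(\kappa,\lambda_0)$, and that $\kappa^{<\kappa}=\kappa\leq\rho<\nu$ in $V_0$. Suppose that $\mathbb C$ is $\rho^{++}$-closed in $V_0$. Then, in $V$, every poset of the form $\mathbb C\times\add(\kappa,\lambda)$ satisfies Clauses \eqref{r2} and \eqref{r3} of Definition~\ref{suitable}.
\end{prop}
\begin{proof}
By Easton's lemma, $\mathbb C$ adds no $\rho^+$-sequences of elements of $V$. After forcing with $\mathbb C$, the poset $\add(\kappa,\lambda)$ has the $\kappa^+$-chain condition. This gives Clause~\eqref{r2}.

Given $r=(r_0,r_1)$, let $\mathbb C^*$ be the full-support product, computed in $V_0$, of $\rho^+$ copies of the cone below $r_0$. Let $\mathbb B^*$ be the product with supports of size ${<}\kappa$ of $\rho^+$ copies of the cone below $r_1$. As before, $\mathbb C^*$ adds no $\rho^+$-sequences over $V$, and $\mathbb B^*$ has the $\kappa^+$-chain condition after it. So the extension by $\mathbb C^*\times\mathbb B^*$ witnesses Clause~\eqref{r3}.
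\end{proof}

\section{Returning to the ground model}\label{returning}

This section contains two lemmas, each of which converts an object in an auxiliary extension into an object in $V$. In the first, the condition at stage $k$ of a decreasing sequence is chosen so as to deal with grade $k$. The ordinal $\gamma$ against which we diagonalize has to be fixed in advance, and for this we first bound all possible runs of the construction.

\begin{lemma}\label{diagonal}
Let $d:[\mu]^2\rightarrow\omega$. Suppose that a $\sigma$-closed poset $\mathbb Q$ forces that $\dot D$ is an unbounded subset of $\mu$ such that, for every $\gamma<\mu$ and every countable $x\s\dot D\cap\gamma$, the set $\{d(\alpha,\gamma)\mid\alpha\in x\}$ is finite.

Then there are an unbounded $I\s\mu$ in $V$ and $k<\omega$ such that:
\begin{equation}\label{star}\tag{$*$}
\forall\beta<\mu\ \ \exists\gamma\in[\beta,\mu)\ \ \forall\alpha\in I\cap\beta\ \ \bigl(d(\alpha,\gamma)\leq k\bigr).
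\end{equation}
\end{lemma}
\begin{proof}
For $q\in\mathbb Q$, let $I_q$ be the set of all $\alpha<\mu$ such that some extension of $q$ forces $\alpha\in\dot D$. For each $\alpha\in I_q$, fix such an extension $q^\alpha$. Every $I_q$ is unbounded in $\mu$.

Suppose that \eqref{star} fails for all pairs of the form $(I_q,k)$. Then we may fix ordinals $\beta(q,k)<\mu$ such that, whenever $\beta(q,k)\leq\gamma<\mu$, there is $\alpha\in I_q\cap\beta(q,k)$ with $d(\alpha,\gamma)>k$. Pick any $q_0\in\mathbb Q$, and define
$$W_0:=\{q_0\},\qquad W_{k+1}:=\{q^\alpha\mid q\in W_k,\ \alpha\in I_q\cap\beta(q,k)\}.$$
By induction, $|W_k|\leq\nu$ for all $k$. So there is $\gamma<\mu$ that exceeds $\beta(q,k)$ for all $k<\omega$ and $q\in W_k$.

Now we descend through these sets. Given $q_k\in W_k$, choose $\alpha_k\in I_{q_k}\cap\beta(q_k,k)$ with $d(\alpha_k,\gamma)>k$, and put $q_{k+1}:=(q_k)^{\alpha_k}\in W_{k+1}$. A lower bound for $\langle q_k\mid k<\omega\rangle$ forces that $\{\alpha_k\mid k<\omega\}\s\dot D\cap\gamma$. But $\{d(\alpha_k,\gamma)\mid k<\omega\}$ is infinite. This is a contradiction.
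\end{proof}

\begin{definition}
The \emph{level} of a node $(\alpha,\xi)\in\mu\times\nu$ is $\alpha$. A \emph{forest} is a strict partial order $\lhd$ on a subset of $\mu\times\nu$ such that:
\begin{enumerate}
\item if $x\lhd y$, then the level of $x$ is smaller than that of $y$;
\item the predecessors of each node are linearly ordered.
\end{enumerate}
A \emph{branch} is a downward closed chain, possibly empty. A set of nodes is \emph{cofinal} iff it meets unboundedly many levels.
\end{definition}

Note that two branches of the same forest whose intersection is cofinal must be equal. Indeed, every node of one of them lies below a common node.

\begin{lemma}\label{branches}
Suppose that $\mathbb R$ is $\rho$-suitable, that $I\s\mu$ is unbounded, and that $\mathcal F$ is a family of at most $\rho$ forests on subsets of $\mu\times\rho$. Let $G$ be $\mathbb R$-generic. In $V[G]$, let $\langle b_\eta\mid\eta<\rho\rangle$ be a sequence of branches of members of $\mathcal F$, such that every level in $I$ is met by some $b_\eta$.

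Then there is $\eta<\rho$ such that $b_\eta$ is cofinal and belongs to $V$.
\end{lemma}
\begin{proof}
Suppose that $r$ forces $\langle\dot b_\eta\mid\eta<\rho\rangle$ to be a counterexample, where $\dot b_\eta$ is a branch of $\dot\lhd_\eta\in\mathcal F$. Work in an extension given by Definition~\ref{suitable}\eqref{r3} for $r$. Write $b^\xi_\eta$ and $\lhd^\xi_\eta$ for the interpretations by $G_\xi$.

If $\xi\neq\xi'$ and ${\lhd^\xi_\eta}={\lhd^{\xi'}_\eta}$, then $b^\xi_\eta\cap b^{\xi'}_\eta$ is not cofinal. For otherwise the two branches are equal and cofinal, and they belong to $V$ by mutual genericity, contrary to the choice of $r$. As $\cf(\mu)>\rho^+$, we may fix a level $\alpha\in I$ above all of these intersections.

For each $\xi<\rho^+$, choose $\eta(\xi)<\rho$ and a node $x_\xi\in b^\xi_{\eta(\xi)}$ of level $\alpha$. There are at most $\rho$ possibilities for the triple $(\eta(\xi),\lhd^\xi_{\eta(\xi)},x_\xi)$, and $\rho^+$ is a cardinal. So two distinct indices have the same triple, contradicting the choice of $\alpha$.
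\end{proof}

\section{The tree property}\label{tree}

In this section, we work under the following assumptions:
\begin{itemize}
\item $(\mathbb P,\ell,c)$ is a poset with stems;
\item $\mathbb Q$ is a poset that narrows $\mathbb P$;
\item for arbitrarily large $\rho<\nu$, there is a $\rho$-suitable poset.
\end{itemize}
Fix a $\mathbb P$-name $\dot T$ such that $\one$ forces $\dot T$ to be a tree of height $\mu$ whose $\alpha^{th}$ level is a subset of $\{\alpha\}\times\nu$ containing $(\alpha,0)$.

For a stem $h$, the \emph{trace} of $\dot T$ at $h$ is the following relation on $\mu\times\nu$:
$$x<_hy\iff\text{some condition with stem }h\text{ forces }x<_{\dot T}y.$$

\begin{lemma}
For every stem $h$, the relation $<_h$ is a forest.
\end{lemma}
\begin{proof}
By Definition~\ref{stems}\eqref{s4}, any two instances of $<_h$ are forced by a single condition with stem $h$. That condition forces $\dot T$ to be a tree with the prescribed levels, and both requirements, as well as transitivity, follow.
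\end{proof}

For $\alpha<\gamma<\mu$, let $d(\alpha,\gamma)$ be the least $k<\omega$ for which there are $\zeta,\xi<\nu_k$ and a stem $h$ with $\ell(h)\leq k$ such that $(\alpha,\zeta)<_h(\gamma,\xi)$. This is well defined, since some condition decides the predecessor of $(\gamma,0)$ on level $\alpha$.

\begin{lemma}\label{generic-levels}
$\mathbb Q$ forces that there is an unbounded $D\s\mu$ such that, for every $\gamma<\mu$ and every countable $x\s D\cap\gamma$, the set $\{d(\alpha,\gamma)\mid\alpha\in x\}$ is finite.
\end{lemma}
\begin{proof}
Let $G$ be $\mathbb Q$-generic, and let $j:V\rightarrow M$ be as in Definition~\ref{narrows}. Put $u:=(\sup(j[\mu]),0)$, which is forced to be a node of $j(\dot T)$. Write $<^M_h$ for the traces of $j(\dot T)$, computed in $M$. For a stem $h$ of $j(\mathbb P)$ and $m<\omega$, let
$$D(h,m):=\{\alpha<\mu\mid\exists\zeta<j(\nu_m)\ \ (j(\alpha),\zeta)<^M_hu\}.$$
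Since $j\restriction\mu\in M$, the map $(h,m)\mapsto D(h,m)$ belongs to $M$.

\begin{claim}
There are $h$ and $m$ such that $D(h,m)$ is unbounded in $\mu$.
\end{claim}
\begin{proof}
Let $K$ be $j(\mathbb P)$-generic over $M$, and work in $M[K]$. For each $\alpha<\mu$, choose $p_\alpha\in K$ and $\zeta_\alpha<j(\nu)$ such that $p_\alpha$ forces $(j(\alpha),\zeta_\alpha)$ to lie below $u$. As $j(\nu)=\sup_{m<\omega}j(\nu_m)$, we may choose $m_\alpha<\omega$ with $\zeta_\alpha<j(\nu_{m_\alpha})$.

By Definition~\ref{narrows}\eqref{n2}, the map that sends $\alpha$ to the pair consisting of the length of $p_\alpha$ and $m_\alpha$ belongs to $M$, hence to $V[G]$. Since $\mathbb Q$ is $\sigma$-closed, $\mu$ has uncountable cofinality in $V[G]$. So this map is constant on an unbounded set, say with second coordinate $m$. By Definition~\ref{stems}\eqref{s3}, the corresponding $p_\alpha$'s have a common stem $h$. Then $D(h,m)$ is unbounded.
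\end{proof}

Let $D:=D(h,m)$ be given by the claim. Suppose that $\gamma<\mu$ and that $x\s D\cap\gamma$ is countable. Then $x\in V$ and $j[x]=j(x)\in M$. By Definition~\ref{stems}\eqref{s4} applied in $M$, there are a single condition $p\in j(\mathbb P)$ and ordinals $\zeta_\alpha<j(\nu_m)$ such that $p$ forces $(j(\alpha),\zeta_\alpha)$ to lie below $u$ for all $\alpha\in x$.

Extend $p$ to a condition $p'$ that decides the predecessor of $u$ on level $j(\gamma)$, say as $(j(\gamma),\xi)$. Then $p'$ forces $(j(\alpha),\zeta_\alpha)$ to lie below $(j(\gamma),\xi)$ for all $\alpha\in x$. Choose $k\geq m$ such that $\xi<j(\nu_k)$ and $p'$ has length at most $k$. For all $\alpha\in x$, we have $j(d)(j(\alpha),j(\gamma))\leq k$, and hence $d(\alpha,\gamma)\leq k$.
\end{proof}

\begin{lemma}\label{stem-branch}
In $V$, there are a stem $h$, some $k<\omega$, an unbounded $J\s\mu$, and nodes $u_\alpha\in\{\alpha\}\times\nu_k$ for $\alpha\in J$, such that $u_\alpha<_hu_{\alpha'}$ for all $\alpha<\alpha'$ in $J$.
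\end{lemma}
\begin{proof}
By Lemmas \ref{generic-levels} and~\ref{diagonal}, fix $I$ and $k$ satisfying \eqref{star}. Let $H:=H_0\cup\dots\cup H_k$. Choose $\rho\geq\nu_k$ such that $H\s\rho$ and there is a $\rho$-suitable poset. Force with that poset, and let $i:V\rightarrow N$ be the resulting embedding. Note that $i$ fixes $H$, $\nu_k$, and all their elements.

Apply $i$ to \eqref{star}, and take $\beta:=\sup(i[\mu])$. This gives $\gamma\in[\beta,i(\mu))$ such that $i(d)(i(\alpha),\gamma)\leq k$ for all $\alpha\in I$. For $h\in H$ and $\xi<\nu_k$, let
$$b_{h,\xi}:=\{x\in\mu\times\nu_k\mid i(x)<^N_h(\gamma,\xi)\}.$$
By elementarity, $b_{h,\xi}$ is a branch of the restriction of $<_h$ to $\mu\times\nu_k$. By the choice of $\gamma$, every level in $I$ is met by one of these branches. So, by Lemma~\ref{branches}, some $b_{h,\xi}$ is cofinal and belongs to $V$. Let $\langle u_\alpha\mid\alpha\in J\rangle$ list its nodes according to their levels.
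\end{proof}

For the rest of the section, fix $h$, $k$, $J$ and $\langle u_\alpha\mid\alpha\in J\rangle$ as in the preceding lemma. The condition that forces $u_\alpha<_{\dot T}u_{\alpha'}$ may depend on both indices, and our next task is to remove this dependence.

For $n<\omega$, let $\mathcal U_n$ consist of all $A\s H_{\ell(h)+n}$ for which there is a condition with stem $h$ all of whose $n$-step extensions have their stems in $A$. By Definition~\ref{stems}\eqref{s4}, $\mathcal U_n$ is closed under finite intersections, and it is clearly closed under supersets. Moreover,
\begin{equation}\label{dagger}\tag{$\dagger$}
x<_hy\implies\{s\in H_{\ell(h)+n}\mid x<_sy\}\in\mathcal U_n.
\end{equation}

\begin{lemma}\label{large-sets}
For every $n<\omega$, there are $\beta_n<\mu$ and a sequence $\langle A^n_\alpha\mid\alpha\in J\setminus\beta_n\rangle$ of elements of $\mathcal U_n$ such that $u_\alpha<_su_{\alpha'}$ whenever $\alpha<\alpha'$ are in $J\setminus\beta_n$ and $s\in A^n_\alpha\cap A^n_{\alpha'}$.
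\end{lemma}
\begin{proof}
Put $H:=H_{\ell(h)+n}$ and $X:=\{u_\alpha\mid\alpha\in J\}$. Choose $\rho\geq\nu_k$ such that $H\cup\{h\}\s\rho$ and there is a $\rho$-suitable poset. Force with it, and let $i:V\rightarrow N$ be the resulting embedding. Pick a node $u^*\in i(X)$ of level at least $\sup(i[\mu])$. For $s\in H$ and $\alpha\in J$, let
$$b_s:=\{x\in X\mid i(x)<^N_su^*\},\qquad Z_\alpha:=\{s\in H\mid u_\alpha\in b_s\}.$$
Each $b_s$ is a branch of the restriction of $<_s$ to $X$. Each $Z_\alpha$ belongs to $N$. Since $i(u_\alpha)<^N_hu^*$, \eqref{dagger} gives $Z_\alpha\in i(\mathcal U_n)$.

Call $s\in H$ \emph{good} iff $b_s$ is cofinal and belongs to $V$. By Lemma~\ref{branches}, the branches $b_s$ for which $s$ is not good cannot meet all levels in $J$. So there is $\alpha^*\in J$ such that every element of $Z_{\alpha^*}$ is good.

By Definition~\ref{suitable}\eqref{r2}, there is a set $\mathcal B\in V$, of size at most $\rho$ in $V$, such that $(s,b_s)\in\mathcal B$ for all good $s$. We may assume that every element of $\mathcal B$ is a pair $(s,b)$, where $s\in H$ and $b$ is a branch of the restriction of $<_s$ to $X$.

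Now work in $V$. Choose $\beta_n<\mu$ such that, for any distinct $(s,b),(s,b')\in\mathcal B$ with the same first coordinate, all nodes of $b\cap b'$ have level below $\beta_n$. Let $\bar\alpha:=\min(J\setminus\beta_n)$ and, for $\alpha\in J\setminus\beta_n$, let
$$A^n_\alpha:=\{s\in H\mid\exists b\ \ (s,b)\in\mathcal B\text{ and }u_{\bar\alpha},u_\alpha\in b\}.$$

$\br$ We have $i(A^n_\alpha)=A^n_\alpha\supseteq Z_{\alpha^*}\cap Z_{\bar\alpha}\cap Z_\alpha$. Thus $i(A^n_\alpha)\in i(\mathcal U_n)$, and so $A^n_\alpha\in\mathcal U_n$.

$\br$ Suppose that $\alpha<\alpha'$ and $s\in A^n_\alpha\cap A^n_{\alpha'}$. The two witnessing branches share the node $u_{\bar\alpha}$, so they are equal by the choice of $\beta_n$. Hence $u_\alpha<_su_{\alpha'}$.
\end{proof}

\begin{lemma}\label{real-branch}
Some condition in $\mathbb P$ forces that $\dot T$ has a cofinal branch.
\end{lemma}
\begin{proof}
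Let $\beta:=\sup_{n<\omega}\beta_n$. For $\alpha\in J\setminus\beta$, use Definition~\ref{stems}\eqref{s4} to find a condition $p_\alpha$ with stem $h$ such that, for every $n<\omega$, all $n$-step extensions of $p_\alpha$ have their stems in $A^n_\alpha$.

Let $\alpha<\alpha'$ be in $J\setminus\beta$, and let $r$ extend both $p_\alpha$ and $p_{\alpha'}$. For $n:=\ell(r)-\ell(h)$, we have $c(r)\in A^n_\alpha\cap A^n_{\alpha'}$. So some condition with stem $c(r)$ forces $u_\alpha<_{\dot T}u_{\alpha'}$, and that condition is compatible with $r$. As $r$ was arbitrary, every common extension of $p_\alpha$ and $p_{\alpha'}$ forces $u_\alpha<_{\dot T}u_{\alpha'}$.

By the $\mu$-chain condition, some condition forces that $p_\alpha$ belongs to the generic filter for unboundedly many $\alpha$. The corresponding nodes $u_\alpha$ then generate a cofinal branch.
\end{proof}

\begin{theorem}\label{transfer}
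Suppose that $(\mathbb P,\ell,c)$ is a poset with stems, that some poset narrows $\mathbb P$, and that there are $\rho$-suitable posets for arbitrarily large $\rho<\nu$. Then $\mathbb P$ forces that $\mu$ has the tree property.
\end{theorem}
\begin{proof}
The cardinal $\mu$ remains regular, by the chain condition. Suppose that some $p$ forces that there is a tree of height $\mu$, with levels of size less than $\mu$ and no cofinal branch. Up to isomorphism, such a tree has the form considered in this section. The hypotheses remain true for the cone below $p$, so Lemma~\ref{real-branch}, applied to that cone, gives a contradiction.
\end{proof}

\section{Stationary reflection at $\aleph_{\omega+1}$}\label{magidor}

In this section, assume $\gch$, let $\kappa_0:=\omega$, and let $\kappa_1<\kappa_2<\cdots$ be supercompact. Put $\nu_n:=\kappa_{n+1}$. Let $W$ be a generic extension of $V$ by the full-support iteration of length $\omega$ that forces with $\col(\kappa_n,{<}\kappa_{n+1})$ at stage $n$. Let $V_n$ be the model obtained after the first $n$ stages.

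For $n\geq1$, the first $n$ stages form a poset of size $\kappa_n$ with the $\kappa_n$-chain condition. Over $V_n$, the remaining stages form a $\kappa_n$-directed-closed poset of size $\mu$. The following standard facts are consequences of this factorization:
\begin{itemize}
\item in $W$, $\gch$ holds, $\kappa_n=\aleph_n$ for all $n$, and $\mu=\aleph_{\omega+1}$;
\item for $n\geq1$, every set of ordinals in $W$ of size less than $\kappa_n$ is contained in a set from $V$ of size less than $\kappa_n$.
\end{itemize}

\begin{lemma}\label{lifting}
Let $n\geq1$. In $W$, there is a $\kappa_n$-closed poset $\mathbb R_n$ forcing that there is a generic embedding $j:W\rightarrow M$ with $\crit(j)=\kappa_{n+1}$, $j[\mu]\in M$ and $\sup(j[\mu])<j(\mu)$.
\end{lemma}
\begin{proof}
Put $\theta:=\kappa_n$ and $\chi:=\kappa_{n+1}$. Write $W=V_n[g][h]$, where $g$ is generic for $\col(\theta,{<}\chi)$ and $h$ is generic for a $\chi$-directed-closed poset $\mathbb S$ whose underlying set is $\mu$. Since $\chi$ is supercompact in $V_n$, fix a $\mu$-supercompactness embedding $j:V_n\rightarrow M'$ with critical point $\chi$. Then $j[\mu]\in M'$ and $\sup(j[\mu])<j(\mu)$. Also,
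$$j(\col(\theta,{<}\chi))=\col(\theta,{<}\chi)\times\mathbb C,\quad\text{where }\mathbb C:=\col(\theta,[\chi,j(\chi))).$$

The poset $\mathbb S$ belongs to $M'[g]$, where it is $\theta$-closed and has size less than $j(\chi)$. By the absorption property of the L\'evy collapse \cite[\S14]{Cum10}, $\mathbb S\times\mathbb C$ is equivalent to $\mathbb C$ in $M'[g]$. So, after forcing over $W$ with $\mathbb C$, we obtain a filter $g'$ that is $\mathbb C$-generic over $M'[g]$, with $h\in M'':=M'[g][g']$. Lift $j$ to $j:V_n[g]\rightarrow M''$.

The set $j[h]$ belongs to $M''$, is directed, and has size less than $j(\chi)$ there. Let $s$ be a lower bound for it in $j(\mathbb S)$. Forcing with $j(\mathbb S)$ below $s$ lifts $j$ to $W$. No sequences of ordinals of length less than $\theta$ have been added to $V_n$, so all such sequences are in $M''$, and $j(\mathbb S)$ is $\theta$-closed in the extension of $W$ by $\mathbb C$. Thus the two-step iteration of $\mathbb C$ and the cone below $s$ is as required.
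\end{proof}

\begin{lemma}\label{APinW}
$\ap_{\aleph_\omega}$ holds in $W$.
\end{lemma}
\begin{proof}
In $V$, write each $\beta<\mu$ as an increasing union $\bigcup_{n<\omega}K(n,\beta)$ with $|K(n,\beta)|\leq\kappa_n$. In $W$, let $\vec a$ enumerate all subsets of all the sets $K(n,\beta)$. Since $\nu$ is a strong limit in $W$, there is a club of limit ordinals $\delta<\mu$ such that, for all $\beta<\delta$ and $n<\omega$, every subset of $K(n,\beta)$ is enumerated before $\delta$. We show that every such $\delta$ is approachable.

$\br$ If $\cf^W(\delta)=\omega$, then any cofinal subset of order type $\omega$ is a witness.

$\br$ Suppose that $\cf^W(\delta)=\kappa_k$ with $k\geq1$, so that $\cf^V(\delta)\geq\kappa_k$. Work in $V$. As $\kappa_k$ is strongly compact, there is a $\kappa_k$-complete ultrafilter $U$ on $\delta$ containing all final segments. For each $\alpha<\delta$ there is $n$ such that $\{\beta<\delta\mid\alpha\in K(n,\beta)\}\in U$. Fix an unbounded $A\s\delta$ on which the same $n$ works. By completeness, every subset of $A$ of size less than $\kappa_k$ is contained in $K(n,\beta)$ for some $\beta<\delta$. By the covering property noted above, this remains true for subsets of $A$ in $W$. So any cofinal subset of $A$ of order type $\kappa_k$ is a witness.
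\end{proof}

\begin{fact}[Shelah; see \cite{She79,Eis10}]\label{preservation}
If $\ap_\nu$ holds and $\theta<\nu$ is regular and uncountable, then every stationary subset of $E^\mu_{<\theta}$ remains stationary after any $\theta$-closed forcing.
\end{fact}

\begin{lemma}\label{reflinW}
In $W$, for every $n\geq1$, any family of at most $\aleph_n$ stationary subsets of $E^\mu_{<\aleph_n}$ reflects simultaneously.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be such a family. Force with $\mathbb R_n$, let $j:W\rightarrow M$ be as in Lemma~\ref{lifting}, and put $\delta:=\sup(j[\mu])$. Then $\delta$ has uncountable cofinality, $j(\mathcal S)=j[\mathcal S]$, and $j$ is continuous at all ordinals of cofinality less than $\kappa_n$.

Let $C\in M$ be a club in $\delta$. Then $j^{-1}[C]$ is unbounded in $\mu$ and contains all its limit points below $\mu$ of cofinality less than $\kappa_n$. By Lemma~\ref{APinW} and Fact~\ref{preservation}, it meets every $S\in\mathcal S$. So, in $M$, all members of $j(\mathcal S)$ reflect at $\delta$. The conclusion follows by elementarity.
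\end{proof}

\section{Failure of the Singular Cardinal Hypothesis}\label{failure}

In this section, assume that every $\nu_n$ is a Laver-indestructible supercompact cardinal; that is, it remains supercompact after any $\nu_n$-directed-closed forcing \cite{Lav78}. Put $\kappa:=\nu_0$. By Solovay's theorem \cite{Sol74}, $2^\nu=\mu$, so we may fix an enumeration $\vec a=\langle a_\xi\mid\xi<\mu\rangle$ of $[\mu]^{<\nu}$. Below, approachability is always with respect to $\vec a$.

The first poset in the next definition is the usual one for forcing approachability. Generic embeddings after it are also used in \cite{CLH16}.

\begin{definition}\hfill
\begin{enumerate}
\item $\mathbb A$ consists of all closed bounded subsets of $\mu$ whose accumulation points are all approachable, ordered by end-extension.
\item For $\theta\in\{\nu_n\mid n<\omega\}$, $\mathbb T_\theta$ consists of all strictly increasing continuous functions $f:\alpha+1\rightarrow\mu$, with $\alpha<\theta$, such that for every $\beta<\alpha$, all subsets of $f[\beta+1]$ occur in $\vec a\restriction f(\beta+1)$. It is ordered by extension.
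\end{enumerate}
\end{definition}

\begin{lemma}\label{thread}
The poset $\mathbb T_\theta$ is $\theta$-closed. The product $\mathbb A\times\mathbb T_\theta$ has a dense $\theta$-directed-closed subset, and it forces that $\cf(\mu)=\theta$.
\end{lemma}
\begin{proof}
The union of a short strictly decreasing sequence in $\mathbb T_\theta$ of limit length becomes a condition once its supremum is added on top. Next, suppose that $f\in\mathbb T_\theta$ and $\alpha$ is a nonzero limit ordinal in its domain. Then $f(\alpha)$ is approachable, as witnessed by any cofinal subset of $f[\alpha]$ of order type $\cf(\alpha)$.

Let $\mathbb D_\theta$ consist of the pairs $(e,f)\in\mathbb A\times\mathbb T_\theta$ such that $\max(e)$ is the last value of $f$. The range of a condition $f$ has fewer than $\mu$ subsets, so every large enough ordinal may be put on top of both $e$ and $f$. Hence $\mathbb D_\theta$ is dense, and the generic function is cofinal in $\mu$.

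A directed subset of $\mathbb D_\theta$ is a chain, ordered by the common top point. Suppose that such a chain has size less than $\theta$ and no strongest element, and let $\delta$ be the supremum of the top points. Adding $\delta$ on top of the union of the second coordinates gives a condition in $\mathbb T_\theta$. So $\delta$ is approachable, and it may also be added on top of the union of the first coordinates. This gives a lower bound in $\mathbb D_\theta$. Finally, $\cf(\mu)=\theta$ in the extension, since there is a cofinal sequence of length at most $\theta$ and no shorter sequences are added.
\end{proof}

It follows that $\mathbb A$ adds no sequences of length less than $\nu$. As $\nu$ is singular and $|\mathbb A|=\mu$, it preserves all cofinalities. Let $A\times B$ be generic for $\mathbb A\times\add(\kappa,\mu^+)$, and put
$$V_0:=V[A],\qquad V_1:=V_0[B].$$
All cofinalities are preserved in $V_1$, where $\kappa$ is inaccessible and $2^\kappa\geq\mu^+$. The poset $\mathbb T_\theta$ is still $\theta$-closed in $V_0$, and $\mathbb T_\kappa$ is still $\kappa$-closed in $V_1$.

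\begin{lemma}
In $V_1$, for every $n<\omega$, $\nu_n^{<\kappa}=\nu_n$ and there is a normal fine $\kappa$-complete ultrafilter on $\mathcal P_\kappa(\nu_n)$.
\end{lemma}
\begin{proof}
This holds in $V[B]$, where $\kappa$ is supercompact. By Lemma~\ref{thread} with $\theta:=\nu_{n+1}$ and Easton's lemma, $V_1$ has no new $\nu_n$-sequences of elements of $V[B]$. So the same ultrafilter works in $V_1$.
\end{proof}

In $V_1$, let $(\mathbb P,\ell,c)$ be the poset with stems of Subsection~\ref{GS}, defined from these ultrafilters.

The next two proofs use a standard observation. Suppose that $T$ is generic over a model $V'$ for a $\theta$-closed poset, and that $j^*:V'[T]\rightarrow M^*$ is elementary. Then $j^*$ restricts to an elementary embedding $j:V'\rightarrow M$, and $M^*$ is a generic extension of $M$ by a poset that is $j(\theta)$-closed in $M$. In particular, $M$ contains all sequences of ordinals from $M^*$ of length less than $j(\theta)$.

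\begin{lemma}\label{Tnarrows}
In $V_1$, $\mathbb T_\kappa$ narrows $\mathbb P$.
\end{lemma}
\begin{proof}
We already know that $\mathbb T_\kappa$ is $\sigma$-closed. Let $T$ be $\mathbb T_\kappa$-generic over $V_1$. By Lemma~\ref{thread}, $V_1[T]$ is a $\kappa$-directed-closed extension of $V$, so $\kappa$ is supercompact there. Fix an embedding $j^*:V_1[T]\rightarrow M^*$ with critical point $\kappa$, such that $j^*(\kappa)>\mu$ and $j^*[\mu]\in M^*$. Let $j:V_1\rightarrow M$ be its restriction.

By the observation above, $j[\mu]\in M$. Since $\cf(\mu)=\kappa$ in $V_1[T]$, we have $\sup(j[\mu])<j(\mu)$. By Fact~\ref{GSfact} and elementarity, $j(\mathbb P)$ adds no bounded subsets of $j(\kappa)$ over $M$. As $\mu<j(\kappa)$, it adds no functions from $\mu$ to $\omega$.
\end{proof}

\begin{lemma}\label{Tsuitable}
In $V_1$, for every cardinal $\rho\in[\kappa,\nu)$, there is a $\rho$-suitable poset.
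\end{lemma}
\begin{proof}
Choose $\theta:=\nu_n>\rho^+$, and let $\mathbb R:=\mathbb T_\theta\times\add(\kappa,\lambda)$ for a large enough $\lambda$. By Proposition~\ref{cohen}, only Definition~\ref{suitable}\eqref{r1} requires an argument.

Let $T\times B'$ be $\mathbb R$-generic over $V_1$. By Lemma~\ref{thread} and indestructibility, $\theta$ is measurable in $V_0[T]$. Take the ultrapower of $V_0[T]$ by a normal measure on $\theta$, and let $i:V_0\rightarrow N_0$ be the restriction of the ultrapower map. Then $\crit(i)=\theta>\rho$. Since $\cf(\mu)=\theta$ in $V_0[T]$, we have $\sup(i[\mu])<i(\mu)$.

It remains to lift $i$ to $V_1$. The model $N_0$ contains all sequences of ordinals from $V_0[T]$ of length less than $\kappa$. Hence $i(\add(\kappa,\mu^+))$ is $\add(\kappa,i(\mu^+))$ as computed in $V_0[T]$. As $\kappa<\crit(i)$, the map $i$ acts on a condition by moving its coordinates. The filter $B\times B'$ is generic over $V_0[T]$, and $\lambda\geq i(\mu^+)$ by the choice of $\lambda$. So we may copy $B$ to the coordinates in $i[\mu^+]$, and use $B'$ to fill the remaining coordinates below $i(\mu^+)$. The result is generic over $N_0$ and contains $i[B]$. Thus $i$ lifts.
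\end{proof}

\begin{lemma}\label{final}
Let $G$ be $\mathbb P$-generic over $V_1$. In $V_1[G]$:
\begin{enumerate}
\item $\kappa$ is a strong limit of countable cofinality, $\mu=\kappa^+$, and $2^\kappa>\kappa^+$;
\item $\ap_\kappa$ holds;
\item $(E^\mu_\kappa)^V$ is a stationary set that does not reflect.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This follows from Fact~\ref{GSfact}, the $\mu$-chain condition, and the fact that $2^\kappa\geq\mu^+$ in $V_1$.

(2) The set $\bigcup A$ is a club in $\mu$. Let $\delta$ be an accumulation point of it such that all finite subsets of $\delta$ occur in $\vec a\restriction\delta$; there are club many such $\delta$.

$\br$ If $\cf^V(\delta)<\kappa$, then the cofinality of $\delta$ is unchanged, and the witness from $V$ still works.

$\br$ Otherwise, $\delta$ has countable cofinality by Fact~\ref{GSfact}, and any cofinal subset of order type $\omega$ is a witness.

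(3) The set is stationary in $V_1$, and it remains so by the $\mu$-chain condition. If $\delta<\mu$ has uncountable cofinality in $V_1[G]$, then $\cf^V(\delta)<\kappa$. So $\delta$ has a club in $V$ consisting of ordinals of $V$-cofinality less than $\kappa$.
\end{proof}

\section{Conclusion}

We can now deduce the two theorems of the introduction.

\begin{cor}
The model $W$ of Section~\ref{magidor} witnesses Theorem~\ref{thmA}.
\end{cor}
\begin{proof}
Work in $W$, and let $\mathbb P$ be the trivial poset of Subsection~\ref{trivial}. By Lemma~\ref{lifting}, $\mathbb R_1$ narrows $\mathbb P$. By the same lemma and Proposition~\ref{closed}, $\mathbb R_{n+2}$ is $\aleph_n$-suitable for every $n<\omega$. So, by Theorem~\ref{transfer}, $\aleph_{\omega+1}$ has the tree property.

We have noted that $\gch$ holds, and $\ap_{\aleph_\omega}$ holds by Lemma~\ref{APinW}. Finally, given finitely many stationary subsets of $\aleph_{\omega+1}$, there is $n\geq1$ such that each of them has stationary intersection with $E^\mu_{<\aleph_n}$. By Lemma~\ref{reflinW}, they reflect simultaneously.
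\end{proof}

\begin{cor}
The model $V_1[G]$ of Section~\ref{failure} witnesses Theorem~\ref{thmB}.
\end{cor}
\begin{proof}
By Lemmas \ref{Tnarrows} and~\ref{Tsuitable}, the hypotheses of Theorem~\ref{transfer} hold in $V_1$. So $\mu$ has the tree property in $V_1[G]$. The remaining assertions are given by Lemma~\ref{final}.
\end{proof}

\begin{remark}
Thus the conjunction of the tree property and approachability at the successor of a singular strong limit decides neither stationary reflection nor $\sch$. The full strength of Lemma~\ref{reflinW} cannot be combined with the failure of $\sch$, since simultaneous reflection of countable families implies $\sch$ (see \cite[\S5]{PRS}). We do not know whether the last item of Theorem~\ref{thmB} can be replaced by simultaneous reflection of finite families.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Adk26} W. Adkisson, \emph{Strong tree properties along many segments of successors of singulars}, preprint, arXiv:2608.07689, 2026.

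\bibitem{Cum10} J. Cummings, \emph{Iterated forcing and elementary embeddings}, in: Handbook of Set Theory, Springer, 2010, 775--883.

\bibitem{eightfold} J. Cummings, S.-D. Friedman, M. Magidor, A. Rinot and D. Sinapova, \emph{The eightfold way}, J. Symb. Log. \textbf{83} (2018), 349--371.

\bibitem{CLH16} J. Cummings and C. Lambie-Hanson, \emph{Bounded stationary reflection}, Proc. Amer. Math. Soc. \textbf{144} (2016), 861--873.

\bibitem{Eis10} T. Eisworth, \emph{Successors of singular cardinals}, in: Handbook of Set Theory, Springer, 2010, 1229--1350.

\bibitem{FM17} L. Fontanella and M. Magidor, \emph{Reflection of stationary sets and the tree property at $\aleph_{\omega^2+1}$}, J. Symb. Log. \textbf{82} (2017), 272--291.

\bibitem{GS08} M. Gitik and A. Sharon, \emph{On SCH and the approachability property}, Proc. Amer. Math. Soc. \textbf{136} (2008), 311--320.

\bibitem{HS20} S. Hachtman and D. Sinapova, \emph{The super tree property at the successor of a singular}, Israel J. Math. \textbf{236} (2020), 473--500.

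\bibitem{Lav78} R. Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. \textbf{29} (1978), 385--388.

\bibitem{Mag82} M. Magidor, \emph{Reflecting stationary sets}, J. Symb. Log. \textbf{47} (1982), 755--771.

\bibitem{MS96} M. Magidor and S. Shelah, \emph{The tree property at successors of singular cardinals}, Arch. Math. Logic \textbf{35} (1996), 385--404.

\bibitem{Nee09} I. Neeman, \emph{Aronszajn trees and failure of the singular cardinal hypothesis}, J. Math. Log. \textbf{9} (2009), 139--157.

\bibitem{Nee14} I. Neeman, \emph{The tree property up to $\aleph_{\omega+1}$}, J. Symb. Log. \textbf{79} (2014), 429--459.

\bibitem{PRS} A. Poveda, A. Rinot and D. Sinapova, \emph{Sigma-Prikry forcing I: The axioms}, Canad. J. Math. \textbf{73} (2021), 1205--1238.

\bibitem{She79} S. Shelah, \emph{On successors of singular cardinals}, in: Logic Colloquium '78, North-Holland, 1979, 357--380.

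\bibitem{Sin12} D. Sinapova, \emph{The tree property at $\aleph_{\omega+1}$}, J. Symb. Log. \textbf{77} (2012), 279--290.

\bibitem{Sol74} R. M. Solovay, \emph{Strongly compact cardinals and the GCH}, in: Proceedings of the Tarski Symposium, Amer. Math. Soc., 1974, 365--372.

\end{thebibliography}
\end{document}
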